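# The Cost of Dominant Strategies in Allocation without Money

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the allocation of $m$ items to $n$ agents when payments are not allowed, and ask how much welfare is lost by requiring dominant strategy rather than Bayesian incentive compatibility. We determine the worst-case loss, up to constant factors, for both additive and unit-demand agents. When an agent's values may be correlated across items, the loss is a factor of $\Theta(\log d/\log\log d)$, where $d=\min(n,m)$. When all values are independent, it is exponentially smaller but still unbounded, namely $\Theta(\log\log n/\log\log\log n)$. The upper bounds convert any Bayesian mechanism into a dominant strategy mechanism that approximately preserves the interim utility of every type of every agent. The lower bounds hold for identically distributed agents. We also give upper bounds for XOS valuations and for agents with private budgets.

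# 1 Introduction

A designer who can charge money gives up no welfare by insisting on dominant strategies, because the VCG mechanism is efficient. School seats, public housing and many other goods, however, are allocated without payments. The designer must then learn how strongly an agent wants an item from the chances at other items that she is willing to give up. Here the choice of solution concept matters. Dominant strategies are incompatible with symmetry and efficiency [27], and a manipulable school choice mechanism can leave every student better off in Bayesian equilibrium than the usual strategyproof one [1].

In terms of design, the difficulty is that a menu without prices works only as a whole. An agent declines a scarce item because something else on her menu is more attractive. A Bayesian mechanism needs this alternative to be attractive on average over the other agents' reports. A dominant strategy mechanism must cope with every profile of reports, including those in which the alternative is in heavy demand.

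This paper answers the question "how much of the optimal Bayesian welfare can be obtained in dominant strategies, without money?" To our knowledge, no upper bound better than the factor $n$ of random dictatorship was known, and no super-constant lower bound was known either.

We assume that types are independent across agents and drawn from known, finitely supported priors. Mechanisms may randomize and may leave items and agents unassigned. Agents maximize expected utility, and values are not normalized. Our results concern the existence of mechanisms, and we make no claims about running time.

The following example shows where the loss comes from. There are $n$ ordinary items and one prize. With probability $1/n$ an agent values the prize enormously. Otherwise she has value $1/2$ for the prize and value $1$ for one random ordinary item. Let every agent name one item, and raffle each item among those who name it. In equilibrium only the agents who need the prize name it. But some ordinary items are wanted by many agents, and an agent who knew that hers was one of them would name the prize. We show that, in slight variants of this example, every dominant strategy mechanism must therefore offer the prize with small probability.

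## Our results and techniques

Our first result is that for additive or unit-demand agents with arbitrary priors, the worst-case ratio between optimal Bayesian welfare and optimal dominant strategy welfare is
$$\Theta\!\left(\frac{\log d}{\log\log d}\right),\qquad d=\min(n,m)$$
(Theorems 6 and 14). The mechanism approaches agents in order and offers each a scaled-down menu from which overloaded items have been removed. Removing even a nearly worthless item can change many choices. We restore control over demand by shrinking the lotteries on the menu. The logarithms of the shrinking factors act as prices, and we show that prices in $[0,1]$ suffice.

Our main result concerns independent item values, the usual assumption in multi-item mechanism design. Here the worst-case ratio over instances with $n$ agents is
$$\Theta\!\left(\frac{\log\log n}{\log\log\log n}\right)$$
(Theorems 11 and 15). To reach this bound the mechanism must tolerate the removal of a $1/\mathrm{polylog}(n)$ fraction of the items, which may include items that matter a great deal to the agent. We draw simulated values for the removed items and compensate the agent for them in kind. The compensation is made of small shares of many other items, chosen so that it behaves like money for almost every type. The crux is to show that enough of this money exists whenever it is needed.

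Both upper bounds hold type by type, so they apply equally to weighted welfare and to the minimum interim utility. In the appendices we prove an $O(\log^2 n/\log\log n)$ bound for XOS valuations, which we do not know to be tight, and we extend the $O(\log d/\log\log d)$ welfare bound to agents with private budgets.

**Related work**

With transfers, linear utilities and independent one-dimensional types, Bayesian and dominant strategy implementation are equivalent, as shown by Manelli and Vincent [22] and Gershkov et al. [17]. The equivalence fails for multi-item revenue maximization [26], although for additive buyers with independent values the gap is constant [25]. Feng and Hartline [14] gave constant upper and lower bounds on the welfare gap for one item and a common public budget, under regularity assumptions.

Allocation by lotteries without money goes back to Hylland and Zeckhauser [20]. Optimal Bayesian mechanisms have been studied in special or large markets [4, 23, 24], and Azevedo and Budish [5] related Bayesian mechanisms to approximately strategyproof ones in large markets. Prior-free work uses other benchmarks, such as normalized welfare [15] or Nash bargaining [2, 10]. When money can be burned, Goldner et al. [18] approximate optimal consumer utility within a constant by simple Bayesian mechanisms.

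We use several known ideas. Reducing to single agent problems with ex ante supply constraints follows Alaei [3]. Pricing the options of a menu so as to reproduce a given distribution of choices is due to Hartline et al. [19] and Bei and Huang [6]. Discarding part of an allocation in place of a payment appears in Cole et al. [10], and Cembrano et al. [7] use such scaling to make approximately strategyproof mechanisms exactly strategyproof. Replacing payments by a law of large numbers is the idea behind the linking mechanisms of Jackson and Sonnenschein [21].

# 2 Notation and definitions

There are $n\ge2$ agents and $m$ items, each in unit supply. Agent $i$ has a type $v_i\in\mathbb R_{\ge0}^m$, drawn independently from a prior with finite support. A *lottery* is a vector in $X$, where $X=[0,1]^m$ for additive agents and $X=\{x\ge0:\sum_jx_j\le1\}$ for unit-demand agents. Type $v$ has utility $v\cdot x$ for lottery $x$.

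A mechanism maps reports to lotteries $x_1,\dots,x_n\in X$ with $\sum_ix_{ij}\le1$ for every $j$. Any such lotteries can be realized jointly; in the unit-demand case this is the Birkhoff–von Neumann theorem. The mechanism is *dominant strategy incentive compatible* (DSIC) if truthful reporting is optimal for every profile of other reports. It is *Bayesian incentive compatible* (BIC) if this holds in expectation over the other agents' types. Its welfare is $\mathrm E[\sum_iv_i\cdot x_i]$. Our mechanisms are DSIC on all of $\mathbb R^m_{\ge0}$, while our lower bounds use only types in the support.

Given a BIC mechanism $M$ and an agent, we drop the agent's index and write $x(v)$ for her interim lottery. We set
$$q=\mathrm E[x(v)],\qquad u(v)=\max_{v'}\,v\cdot x(v'),$$
where $v'$ ranges over the support. The function $u$ is defined and monotone on $\mathbb R^m_{\ge0}$, and it equals $v\cdot x(v)$ on the support. A mechanism *$\alpha$-preserves* $M$ if it gives every type $v$ in the support of every agent an interim utility of at least $u(v)/\alpha$.

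For a set $D$ of items, $R$ always denotes its complement, and $x_D$ is the vector $x$ with the coordinates outside $D$ set to zero. Throughout,
$$K=\lceil\log_2n\rceil+2,\qquad \epsilon=1/K.$$
Note that $1-\epsilon/2\ge e^{-\epsilon}$.

**Probabilistic tools**

We use the following standard forms of the Chernoff and Efron–Stein bounds.

**Fact 1.** *Let $S$ be a sum of independent $[0,1]$-valued variables, with mean $\lambda$. Then $\mathrm E[e^S]\le e^{2\lambda}$. If $\lambda\le N$ and $0<\gamma\le1$, then $\Pr[|S-\lambda|>\gamma N]\le2e^{-\gamma^2N/3}$. A function of at most $n$ independent variables, each of which can change it by at most $1$, has variance at most $n$.*

We also need a version of Shearer's lemma [9].

**Lemma 2.** *Let $g$ have independent, finitely supported coordinates, and let $\Pr[g\in\mathcal E]\ge\beta>0$. Let $D$ be an independent random set with $\Pr[j\in D]\le\eta$ for all $j$. Then with probability at least $1-\eta\ln(1/\beta)$, some point of $\mathcal E$ agrees with $g$ on $D$.*

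*Proof.* Let $\mu$ be the law of $g$, and let $\nu$ be $\mu$ conditioned on $\mathcal E$. The chain rule gives $\sum_jh_j=\mathrm{KL}(\nu\|\mu)\le\ln(1/\beta)$, where $h_j\ge0$ is the expected divergence of coordinate $j$ given all earlier coordinates. By convexity, conditioning on fewer coordinates can only lower this divergence. So the marginals of $\nu$ and $\mu$ on $D$ have divergence at most $\sum_{j\in D}h_j$.

Let $p_D$ be the probability of the stated event for a fixed $D$. The event is certain under $\nu$, so the divergence of the marginals is at least $\ln(1/p_D)\ge1-p_D$. Now average over $D$. □

# 3 Obtaining dominant strategies

We fix a BIC mechanism $M$. We first show how to repair a menu whose incentives are slightly wrong, and how to combine single agent menus into a DSIC mechanism. We then construct the menus, first for arbitrary priors and then for independent item values.

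## 3.1 Single agent settings

An *option* $o$ hands out item $j$ with probability $o_j$ and gives type $v$ a utility $U(v,o)\ge0$. Outside the appendices, options are simply lotteries. *Shrinking* an option by $\alpha\le1$ means carrying it out with probability $\alpha$, which multiplies both quantities by $\alpha$. A *menu* is a finite set of options together with the empty option. A *menu rule* gives each type a favorite option from a menu, possibly breaking ties at random.

**Lemma 3.** *Let $O$ be a finite set of options, and let $G$ be a set of types with probability at least $1-1/(4n)$. Suppose that each $v\in G$ has a designated option $y(v)\in O$ with*
$$U(v,y(v))\ge e^{-\epsilon}\max_{o\in O}U(v,o).$$
*Then we can shrink each option by a factor in $[1/e,1]$ so that the resulting menu has a rule $z$ with*
$$\mathrm E[z_j(v)]\le2\,\mathrm E[y_j(v)\mathbf 1_{v\in G}]+1/n\quad\text{for all }j.$$

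*Proof.* Types with utility zero for every option take the empty option, and we omit them from all probabilities and expectations below. Let $\nu_o=\Pr[v\in G,\ y(v)=o]$. Choose $\pi\in[0,1]^O$ to minimize the convex, piecewise linear function
$$\mathrm E\Big[\max_{o}\big(\ln U(v,o)-\pi_o\big)\Big]+2\sum_o\nu_o\pi_o,$$
and shrink $o$ by $e^{-\pi_o}$. The subgradients at $\pi$ are the vectors $2\nu-\xi$, where $\xi_o$ is the probability that $o$ is chosen under some tie-breaking rule. By optimality, there is a tie-breaking rule with
$$\xi_o\ge2\nu_o\ \text{ if }\pi_o>0,\qquad \xi_o\le2\nu_o\ \text{ if }\pi_o<1.$$
It therefore suffices to show that the options with $\pi_o=1$ are chosen with total probability at most $1/n$.

Let $h_r=\sum_{o:\pi_o\ge r\epsilon}\xi_o$. If $v\in G$ chooses $o$, then $\pi_{y(v)}\ge\pi_o-\epsilon$, since otherwise she would strictly prefer $y(v)$. Hence for $r\ge2$,
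$$h_r\le\frac1{4n}+\sum_{o:\pi_o\ge(r-1)\epsilon}\nu_o\le\frac1{4n}+\frac{h_{r-1}}2.$$
Since $h_1\le1$, we get $h_K\le1/(2n)+2^{1-K}\le1/n$. □

## 3.2 Settings with many agents

The reduction to a single agent rests on the following notion.

**Definition 1.** *An **$\eta$-robust scheme** for an agent specifies, for every set $D$ of items, a random menu rule $z^D$ whose menu uses no item of $D$, such that:*

*(a) for every $D$ and $j$, we have $\mathrm E[z_j^D(v)]\le2q_j+3/n$, where the expectation is over $v$ and the scheme's coins;*

*(b) if $D$ is random with $\Pr[j\in D]\le\eta$ for all $j$, then every fixed type $v$ in the support gets expected utility at least $u(v)/40$.*

For $\eta\in(0,1)$, let $L(\eta)$ be the least positive integer $L$ with $(5e/L)^L\le\eta$. Thus $L(\eta)=O(\log(1/\eta)/\log\log(1/\eta))$ as $\eta\to0$.

**Lemma 4.** *If every agent has an $\eta$-robust scheme, then some DSIC mechanism $40(L(\eta)+1)$-preserves $M$.*

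*Proof.* Let $L=L(\eta)$, and consider the agents in a fixed order. When agent $i$ is reached, the *load* of item $j$ is $\ell_j=\sum_{i'<i}z_{i'j}$. Let $D_i$ be the set of items with load at least $L$. Apply her scheme to $D_i$ and her report, using fresh coins, and call the resulting lottery $z_i$. She receives $z_i/(L+1)$.

Loads never exceed $L+1$, so the mechanism is feasible. Each agent receives a favorite option from a menu that she cannot influence, so it is DSIC.

Now suppose that reports are truthful. Given any history, $z_{ij}\in[0,1]$ has mean at most $2q_{ij}+3/n$, and these bounds sum over $i$ to at most $5$. Using $e^{\theta z}\le1+(e^\theta-1)z$ one agent at a time, we get $\mathrm E[e^{\theta\ell_j}]\le\exp(5(e^\theta-1))$ for $\theta\ge0$. Taking $e^\theta=L/5$ gives $\Pr[j\in D_i]\le(5e/L)^L\le\eta$. Since $D_i$ is independent of $v_i$, property (b) applies. □

## 3.3 Correlated item values

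If items are removed rarely enough, then almost every type still finds her original lottery nearly optimal.

**Lemma 5.** *Every agent has an $\eta$-robust scheme for $\eta=1/(2m)$, and one for $\eta=\epsilon/(32n)$.*

*Proof.* For the first scheme, use the rule $x(\cdot)$ if $D=\emptyset$, and offer nothing otherwise. The former happens with probability at least $1/2$.

For the second, call $v$ *bad* for $D$ if $v\cdot x(v)_D>\epsilon u(v)/2$. Call $D$ *acceptable* if the bad types have probability at most $1/(4n)$. If $D$ is not acceptable, offer nothing. Otherwise apply Lemma 3 to the options $x(v')_R$, designating $x(v)_R$ for each type $v$ that is not bad. Her designated option is worth at least $(1-\epsilon/2)u(v)$ and no option is worth more than $u(v)$. So the lemma applies and gives (a).

For (b), Markov's inequality shows that each type is bad with probability at most $2\eta/\epsilon=1/(16n)$. A second application shows that $D$ is acceptable with probability at least $3/4$. Type $v$ can always choose the shrunken copy of $x(v)_R$, so her expected utility is at least
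$$\frac1e\sum_jv_jx_j(v)\Pr[D\text{ acceptable},\ j\notin D]\ge\frac{u(v)}{2e}.\tag{1}$$
□

Lemmas 4 and 5 together prove our first upper bound.

**Theorem 6.** *For additive or unit-demand agents, every BIC mechanism is $O(\log d/\log\log d)$-preserved by a DSIC mechanism, where $d=\min(n,m)$.*

## 3.4 Independent item values

We now assume that the coordinates of $v$ are independent, and construct a scheme with $1/\eta=\mathrm{polylog}(n)$. The scheme draws a simulated type $g$ from the prior and treats an agent of type $v$ as having type
$$\tilde v=v_R+g_D.$$
For every fixed $D$, this type is distributed according to the prior. If we could give the agent $x(\tilde v)_R$ together with $g_D\cdot x(\tilde v)$ in cash, her incentives would be exactly those in $M$. We will build a substitute for the cash out of the items in $R$.

**Parameters.** Let $\gamma=\epsilon/20$. We group values into $\kappa$ classes, and each class will have its own currency. For additive agents, let $\kappa=1$ and $\theta_0=0$. For unit-demand agents, let $\kappa=\lceil\log_2(1/\gamma)\rceil+1$ and $\theta_k=2^{-k}$ for $0\le k<\kappa$. The *class* of a value is the least $k$ for which it is at least $\theta_k$. Values without a class occur only in the unit-demand case, and they are below $\gamma$. Set
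$$\beta=\frac1{250\kappa n},\qquad N=\frac{3\ln(1/\beta)}{\gamma^2},\qquad\eta=\frac{\gamma}{20\kappa^2N}.$$
Then $1/\eta=\mathrm{polylog}(n)$ and $N\ge4\kappa$. By Fact 1, a sum $S$ of independent indicators satisfies
$$\mathrm E[S]\le\ln(1/\beta)\quad\Longrightarrow\quad\Pr[S>\gamma N]\le\beta.\tag{2}$$

Let $s$ be the least number with $\Pr[u(v)\le s]\ge\beta$. We deal with $s=0$ in the proof of Lemma 10. Until then we assume $s>0$ and rescale values so that $s=1$; classes refer to the rescaled values. Thus $\Pr[u(v)<1]\le\beta\le\Pr[u(v)\le1]$.

**Currencies.** Let $\tau_j=\max_vx_j(v)$, and ignore items with $\tau_j=0$. Note that $u(v)\ge\tau_jv_j$. Define
$$t_j(v_j)=\min(\tau_jv_j,1),\qquad a_j(v_j)=\mathrm E[x_j(v)\mid v_j].$$
Adding the two incentive constraints between types that differ only in coordinate $j$ shows that $x_j$ is non-decreasing in $v_j$. By independence, so is $a_j$. For each class $k$ define the non-decreasing functions
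$$f_{jk}(v_j)=\mathbf 1[v_j\ge\theta_k]\cdot\min\Big(1,\frac{a_j(v_j)}{\tau_j\delta_k}\Big),$$
where $\delta_k$ is the least number in $[\beta,\infty)$ for which $\sum_j\mathrm E[t_jf_{jk}]\le N$. Call $k$ *active* if $\delta_k>\beta$. By continuity, the sum equals $N$ for an active class. In all cases,
$$\mathrm E[\tau_jf_{jk}(v_j)]\le q_j/\delta_k.\tag{3}$$

One unit of currency $k$ will essentially be the vector $(\tau_jf_{jk}(v_j)/N)_j$. By (3), we can afford to hand it out with probability about $\delta_k$. The next lemma shows that misreporting hardly changes its worth.

**Lemma 7.** *There is a set of **typical** types, of probability at least $1-6\kappa\beta$, such that for all typical $v$ and $v'$:*

*(i) $u(v)\ge1$, and at most $\gamma N$ items have $\tau_jv_j>1$;*

*(ii) for every active $k$,*
$$\sum_jt_j(v_j)f_{jk}(v_j)\ge(1-2\gamma)N\quad\text{and}\quad\sum_jt_j(v_j)f_{jk}(v'_j)\le(1+2\gamma)N.$$

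*Proof.* The events $\tau_jv_j>1$ are independent, and none of them occurs when $u(v)\le1$. So their expected number $\lambda$ satisfies $e^{-\lambda}\ge\beta$. By (2), condition (i) fails with probability at most $2\beta$.

For (ii), fix $j$ and an active $k$. Let $t^p$ and $f^p$ be the values of $t_j$ and $f_{jk}$ at the $p$th smallest point in the support of $v_j$, and let $f^0=0$. At that point define
$$P_{jk}=\sum_{h\le p}t^h(f^h-f^{h-1}),\qquad A_{jk}=\sum_{h\le p}(t^p-t^h)(f^h-f^{h-1}).$$
These are the usual payment and utility for the monotone allocation rule $f_{jk}$. Both lie in $[0,1]$, and they sum to $t^pf^p$. The expression $\sum_{h\le p'}(t^p-t^h)(f^h-f^{h-1})$ is maximized at $p'=p$, so
$$t_j(v_j)f_{jk}(v'_j)\le A_{jk}(v_j)+P_{jk}(v'_j),$$
with equality when $v_j=v_j'$.

The means of $\sum_jA_{jk}(v_j)$ and $\sum_jP_{jk}(v_j)$ add up to $N$. Call $v$ typical if it satisfies (i) and, for every active $k$, both sums are within $\gamma N$ of their means. This implies (ii). By Fact 1, the total probability of failure is at most $2\beta+4\kappa\beta\le6\kappa\beta$. □

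**The amount owed.** Given $D$ and $g$, let $J_k$ be the set of $j\in D$ such that $g_j$ has class $k$ and $f_{jk}(g_j)<1$. Define
$$w_k(v)=\sum_{j\in J_k}t_j(g_j)\,x_j(\tilde v)/\tau_j.$$
We call the pair $(D,g)$ *acceptable* if it satisfies the following conditions.

- (A1) $u(g_D)\le1$.
- (A2) $\sum_{j\in D}t_j(g_j)f_{jk}(g_j)\le\gamma/\kappa$ for every $k$.
- (A3) $\mathrm E_v[w_k(v)]\le\gamma\delta_k/\kappa$ for every $k$.
- (A4) $\Pr_v[\tilde v\text{ is not typical}]\le60\kappa\beta$.

**Lemma 8.** *If $\Pr[j\in D]\le\eta$ for all $j$, then $(D,g)$ is acceptable with probability at least $3/4$.*

*Proof.* Apply Lemma 2 to the event $u\le1$. Since $u$ is monotone, (A1) fails with probability at most $\eta\ln(1/\beta)\le1/20$.

Each sum in (A2) has mean at most $\eta N$. For (A3), note that for $j\in D$ we have $\mathrm E[x_j(\tilde v)\mid D,g_j]=a_j(g_j)$, and that this equals $\tau_j\delta_kf_{jk}(g_j)$ when $j\in J_k$. So $\mathrm E_{D,g,v}[w_k(v)]\le\eta\delta_kN$. By Markov's inequality and a union bound over $k$, each of (A2) and (A3) fails with probability at most $\eta N\kappa^2/\gamma=1/20$.

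Finally, (A4) fails with probability at most $1/10$, by Lemma 7 and Markov's inequality. □

Fix an acceptable pair. By (A1), $t_j(g_j)=\tau_jg_j$ for $j\in D$, so $w_k(v)=\sum_{j\in J_k}g_jx_j(\tilde v)$. Let
$$T_k=\{v:w_k(v)>\gamma/\kappa\},\qquad W(v)=\sum_{k:\,v\in T_k}w_k(v).$$
The types in $T_k$ are those we pay in currency $k$, and $\Pr[T_k]\le\delta_k$ by (A3). Moreover,
$$g_D\cdot x(\tilde v)-3\gamma\le W(v)\le g_D\cdot x(\tilde v)\le1.\tag{4}$$
The last inequality follows from (A1). For the first, note that $W(v)$ omits three kinds of terms. Items of some class $k$ with $f_{jk}(g_j)=1$ contribute at most $\gamma$ in total, by (A2). Items without a class contribute at most $\gamma$, since the agent is then unit-demand. Classes with $v\notin T_k$ also contribute at most $\gamma$.

**Paying in kind.** The event $T_k$ may be correlated with the items that make up the currency, so we must leave some items out. Call $j\in R$ *$k$-revealing* for $v$ if $\Pr[T_k\mid v_j]>4\delta_k$. Call $v$ *good* if

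- $\tilde v$ is typical;
- $v\notin T_k$ for every inactive $k$; and
- $v$ has at most $\gamma N$ $k$-revealing items for every active $k$.

Let $c^k_j(v)=\tau_jf_{jk}(v_j)/N$ if $j\in R$ is not $k$-revealing, and $c^k_j(v)=0$ otherwise. For good $v$ define
$$y(v)=\frac17\Big(x(\tilde v)_R+\sum_{k:\,v\in T_k}w_k(v)\,c^k(v)\Big).$$
Only active classes appear in this sum. Let $O$ consist of these vectors, together with $x(v')_R/7$ for every $v'$ in the support.

**Lemma 9.** *For an acceptable pair, the good types have probability at least $1-1/(4n)$. For every good $v$ we have $y(v)\in X$ and $v\cdot y(v)\ge e^{-\epsilon}\max_{o\in O}v\cdot o$.*

*Proof.* We first bound the probability. Let $S$ be the number of $k$-revealing items. It is a sum of independent indicators; let $\lambda$ be its mean. By the definition of revealing items, $\mathrm E[S\mathbf 1_{T_k}]\ge4\delta_k\lambda$. On the other hand, $S\le b+e^{S-b}$ for $b=2\lambda+\ln(1/\beta)$, so Fact 1 gives
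$$\mathrm E[S\mathbf 1_{T_k}]\le\delta_kb+\beta\le\delta_k\big(2\lambda+\ln(1/\beta)+1\big).$$
Hence $\lambda\le\ln(1/\beta)$, and $\Pr[S>\gamma N]\le\beta$ by (2). For an inactive class, $\Pr[T_k]\le\delta_k=\beta$. Together with (A4), this shows that a type fails to be good with probability at most $61\kappa\beta\le1/(4n)$.

Next we check feasibility. In the additive case, each coordinate of $7y(v)$ is at most $2$. In the unit-demand case, $v_j\ge\theta_k$ implies $\tau_j\le t_j(v_j)/\theta_k$. By Lemma 7(ii), the coordinates of $c^k(v)$ therefore sum to at most $2/\theta_k$. Now $w_0(v)/\theta_0\le1$. Also $\sum_{k\ge1}w_k(v)/\theta_k\le2$, because values of class $k\ge1$ are below $2\theta_k$. So the coordinates of $7y(v)$ sum to at most $1+2\cdot3=7$.

Finally we check incentives. Let $v$ and $v'$ be good, and write $\tilde u=u(\tilde v)\ge1$. At most $\gamma N$ items of $R$ have $\tau_jv_j>t_j(v_j)$, and each of them has $\tau_jv_j\le\tilde u$. Applying Lemma 7(ii) to $\tilde v$ and $\tilde v'$, we get for active $k$ that
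$$v\cdot c^k(v')\le1+2\gamma+\gamma\tilde u\le1+3\gamma\tilde u.$$
The same lemma gives $v\cdot c^k(v)\ge1-4\gamma$. Here we lose at most $\gamma$ for the items in $D$, by (A2), and at most $\gamma$ for the revealing items. Using (4), we conclude that
$$7\,v\cdot y(v')\le\tilde v\cdot x(\tilde v')+3\gamma\tilde u\le(1+3\gamma)\tilde u,$$
$$7\,v\cdot y(v)\ge\tilde v\cdot x(\tilde v)-7\gamma\ge(1-7\gamma)\tilde u.$$
The remaining options are worth at most $u(v_R)/7\le\tilde u/7$ to type $v$. The claim follows, since $(1-7\gamma)/(1+3\gamma)\ge1-10\gamma=1-\epsilon/2$. □

**Lemma 10.** *An agent with independent item values has an $\eta$-robust scheme for the value of $\eta$ above.*

*Proof.* Draw $g$. If $(D,g)$ is not acceptable, offer nothing. Otherwise apply Lemma 3 to $O$ and $y$, as Lemma 9 allows.

For (a), fix $D$. For every $g$ that makes the pair acceptable, conditioning on $v_j$ and using (3) gives
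$$\mathrm E_v[\mathbf 1_{T_k}c_j^k(v)]\le4\delta_k\,\mathrm E[\tau_jf_{jk}]/N\le4q_j/N.$$
Also $w_k\le1$ and $\mathrm E_{g,v}[x_j(\tilde v)]=q_j$. Taking $y=0$ wherever it is undefined, we get $\mathrm E_{g,v}[y_j(v)]\le(q_j+4\kappa q_j/N)/7\le q_j$. Lemma 3 now gives (a).

For (b), type $v$ can choose the shrunken copy of $x(v)_R/7$. By Lemma 8 and the calculation in (1), her expected utility is at least $u(v)/(14e)\ge u(v)/40$.

It remains to treat $s=0$. In this case call $(D,g)$ acceptable if $u(g_D)=0$. By Lemma 2 this has probability at least $3/4$. For such a pair, $v\cdot x(v')_R=\tilde v\cdot x(v')$ for all $v$ and $v'$. So $y(v)=x(\tilde v)_R$ is a favorite of type $v$ among the options $x(v')_R$. Applying Lemma 3 to these options gives (a) and (b) as before. □

Since $1/\eta=\mathrm{polylog}(n)$, Lemmas 4 and 10 give our main upper bound.

**Theorem 11.** *For additive or unit-demand agents with independent item values, every BIC mechanism is $O(\log\log n/\log\log\log n)$-preserved by a DSIC mechanism.*

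# 4 Separating the solution concepts

We now show that Theorems 6 and 11 are tight, even for total welfare. Both lower bounds come from one family of instances, modeled on the example in the introduction. Our BIC mechanism gives each agent at most one item, while our bound on DSIC mechanisms uses only the supply constraints. The results therefore hold for both additive and unit-demand agents.

## 4.1 A family of instances

There are $n$ i.i.d. agents, a prize (item $0$), and ordinary items $1,\dots,n$. Call an ordinary item $j$ *dominant* for $v$ if $v_j>n\sum_{k\ne j}v_k$, where the sum includes the prize. We require the prior to be symmetric in the ordinary items and to satisfy the following conditions.

- (P1) Ordinary values lie in $\{0\}\cup[1,V]$. The prize has value $H=n^3V$ with probability $1/n$, and value $1/2$ otherwise.
- (P2) The type $(1/2,0,\dots,0)$ has probability at most $1/n$.
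- (P3) The *plain type* for $j$, which has $v_0=1/2$, $v_j=1$ and all other values zero, has probability $\rho>0$.
- (P4) Each ordinary item is dominant with probability $\psi\ge1/(4n)$.

**Lemma 12.** *Some BIC mechanism has welfare at least $H/3$.*

*Proof.* An agent enters a raffle for the prize if $v_0=H$ or all her ordinary values are zero. Otherwise she enters a raffle for her best ordinary item, with ties broken uniformly. Each item goes to a uniformly random entrant.

An agent enters a given ordinary raffle with probability at most $1/n$, and the prize raffle with probability at most $2/n$. By symmetry and Jensen's inequality, all ordinary raffles have the same interim winning probability, which is at least $1/2$. The prize raffle has winning probability at least $1/3$.

A type with $v_0=1/2$ and a positive ordinary value thus gets at least $1/2$ from her raffle, and at most $1/2$ from the prize raffle. A type with $v_0=H$ gets at least $H/3\ge V$ from the prize raffle. So every type is entered in a raffle she likes best, and the types with $v_0=H$ contribute at least $H/3$ to welfare. □

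**Lemma 13.** *For every integer $1\le L<n$, every DSIC mechanism has welfare at most*
$$H\left(\frac5L+e(8L)^L\Big(\frac1{\sqrt n}+\frac1{\rho n^2}\Big)\right).$$

*Proof.* Let $\tau_{ij}$ be the largest probability of item $j$ that agent $i$ can get by any report in the support. Let $C_i$ be the set of ordinary items that are dominant for at least $L$ other agents. Both depend only on $v_{-i}$. We have $\mathrm E|C_i|=n\varphi$, where, since $1/(4n)\le\psi\le1/n$,
$$\varphi\ge\binom{n-1}L\psi^L(1-\psi)^{n-1}\ge\frac1{e(8L)^L}.$$

We first show that the items in $C_i$ are offered with small probability. If $j$ is dominant for agent $i$, then DSIC implies $x_{ij}\ge\tau_{ij}-1/n$. Consider the agents $i$ whose dominant item lies in $C_i$. They form groups of more than $L$ agents with a common dominant item, so on average they receive at most $1/L$ of it. Their expected number is $\psi n^2\varphi$. Since $v_i$ is independent of $v_{-i}$, we get
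$$\psi\sum_i\mathrm E\sum_{j\in C_i}\Big(\tau_{ij}-\frac1n\Big)\le\frac{\psi n^2\varphi}L,\quad\text{and so}\quad\sum_i\mathrm E\sum_{j\in C_i}\tau_{ij}\le\frac{2n^2\varphi}L.\tag{5}$$

Next, if agent $i$ has the plain type for $j$, then DSIC implies $x_{ij}+x_{i0}/2\ge\tau_{i0}/2$. Hence $x_{i0}\ge\tau_{i0}-2\tau_{ij}$. There is only one prize, so
$$\rho\sum_i\mathrm E\sum_{j\in C_i}(\tau_{i0}-2\tau_{ij})\le1.\tag{6}$$

Changing one agent's type changes $|C_i|$ by at most $1$. By Fact 1 and $\tau_{i0}\in[0,1]$, we have $\mathrm E[\tau_{i0}|C_i|]\ge n\varphi\,\mathrm E[\tau_{i0}]-\sqrt n$. Writing $\bar\tau=\frac1n\sum_i\mathrm E[\tau_{i0}]$, we obtain from (5) and (6) that
$$\bar\tau\le\frac4L+\frac1\varphi\Big(\frac1{\sqrt n}+\frac1{\rho n^2}\Big).$$
Giving the prize to agents who value it at $H$ contributes at most $H\bar\tau$ to welfare. Everything else contributes at most $(n+1)V\le H/L$. □

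## 4.2 Correlated item values

With probability $1/n$, let the type be $(H,0,\dots,0)$. Otherwise let $v_0=1/2$, give one uniformly random ordinary item the value $1$ or $n$ with equal probability, and give the rest value zero. Conditions (P1)–(P4) hold with $V=n$ and $\rho=\psi=(n-1)/(2n^2)$.

Take the largest $L$ with $L(8L)^L\le\sqrt n$, so that $L=\Theta(\log n/\log\log n)$. Lemma 13 bounds DSIC welfare by $O(H/L)$, while Lemma 12 gives BIC welfare $H/3$. For general $n$ and $m$, we use this instance with $d-1$ agents and $d$ items, and pad it with zero values.

**Theorem 14.** *For all $n$ and $m$, there are additive and unit-demand instances in which optimal BIC welfare exceeds optimal DSIC welfare by a factor of $\Omega(\log d/\log\log d)$.*

## 4.3 Independent item values

Let $\lambda=\frac n2(1-n^{-1/n})$, which is asymptotic to $\frac12\ln n$. Draw the value of the prize as in (P1), with $V=n^{3n}$. Independently, let each ordinary value be

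- $1$, with probability $\lambda/n$;
- uniform on $\{n^3,n^6,\dots,n^{3n}\}$, with probability $\lambda/n$ (we call these values *large*);
- $0$, with the remaining probability $n^{-1/n}$.

All ordinary values vanish with probability $1/n$, so (P2) holds. Condition (P3) holds with $\rho\ge\lambda/(2n^2)$. A dominant item exists whenever $v_0=1/2$, some value is large, and no two large values are equal. This fails with probability at most $1/n+e^{-\lambda}+\lambda^2/n$, so (P4) holds for large $n$ by symmetry.

Take the largest $L$ with $L(8L)^L\le\lambda$, so that $L=\Theta(\log\log n/\log\log\log n)$. Lemma 13 again bounds DSIC welfare by $O(H/L)$. Comparing with Lemma 12 completes the proof of our main result.

**Theorem 15.** *There are additive and unit-demand instances with $n$ i.i.d. agents, $n+1$ items and independent item values in which optimal BIC welfare exceeds optimal DSIC welfare by a factor of $\Omega(\log\log n/\log\log\log n)$.*

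# References

[1] A. Abdulkadiroğlu, Y.-K. Che, and Y. Yasuda. Resolving conflicting preferences in school choice: The "Boston mechanism" reconsidered. *American Economic Review*, 2011.

[2] R. Abebe, R. Cole, V. Gkatzelis, and J. D. Hartline. A truthful cardinal mechanism for one-sided matching. In *SODA*, 2020.

[3] S. Alaei. Bayesian combinatorial auctions: Expanding single buyer mechanisms to many buyers. *SIAM Journal on Computing*, 2014.

[4] I. Ashlagi and P. Shi. Optimal allocation without money: An engineering approach. *Management Science*, 2016.

[5] E. M. Azevedo and E. Budish. Strategy-proofness in the large. *Review of Economic Studies*, 2019.

[6] X. Bei and Z. Huang. Bayesian incentive compatibility via fractional assignments. In *SODA*, 2011.

[7] J. Cembrano, M. Klimm, M. Knaack, and A. Merino. Strategyproof mechanisms without money for 2-exchange systems. arXiv:2612.01278, 2026.

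[8] S. Chawla, D. Malec, and A. Malekian. Bayesian mechanism design for budget-constrained agents. In *EC*, 2011.

[9] F. Chung, R. Graham, P. Frankl, and J. Shearer. Some intersection theorems for ordered sets and graphs. *Journal of Combinatorial Theory, Series A*, 1986.

[10] R. Cole, V. Gkatzelis, and G. Goel. Mechanism design for fair division: Allocating divisible items without payments. In *EC*, 2013.

[11] S. Dobzinski and R. Paes Leme. Efficiency guarantees in auctions with budgets. In *ICALP*, 2014.

[12] U. Feige. On maximizing welfare when utility functions are subadditive. *SIAM Journal on Computing*, 2009.

[13] M. Feldman, N. Gravin, and B. Lucier. Combinatorial auctions via posted prices. In *SODA*, 2015.

[14] Y. Feng and J. D. Hartline. An end-to-end argument in mechanism design (prior-independent auctions for budgeted agents). In *FOCS*, 2018.

[15] A. Filos-Ratsikas, S. K. S. Frederiksen, and J. Zhang. Social welfare in one-sided matchings: Random priority and beyond. In *SAGT*, 2014.

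[16] D. Fotakis, K. Lotidis, and C. Podimata. A bridge between liquid and social welfare in combinatorial auctions with submodular bidders. In *AAAI*, 2019.

[17] A. Gershkov, J. K. Goeree, A. Kushnir, B. Moldovanu, and X. Shi. On the equivalence of Bayesian and dominant strategy implementation. *Econometrica*, 81(1):197–220, 2013.

[18] K. Goldner, T. Lundy, and T. Tsilivis. A constant-factor approximation to multidimensional consumer utility. arXiv:2610.10516, 2026.

[19] J. D. Hartline, R. Kleinberg, and A. Malekian. Bayesian incentive compatibility via matchings. In *SODA*, 2011.

[20] A. Hylland and R. Zeckhauser. The efficient allocation of individuals to positions. *Journal of Political Economy*, 1979.

[21] M. O. Jackson and H. F. Sonnenschein. Overcoming incentive constraints by linking decisions. *Econometrica*, 2007.

[22] A. M. Manelli and D. R. Vincent. Bayesian and dominant-strategy implementation in the independent private-values model. *Econometrica*, 2010.

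[23] A. Miralles. Cardinal Bayesian allocation mechanisms without transfers. *Journal of Economic Theory*, 2012.

[24] F. Tokarski. Targeting without transfers. arXiv:2602.00487, 2026.

[25] A. C.-C. Yao. An $n$-to-1 bidder reduction for multi-item auctions and its applications. In *SODA*, 2015.

[26] A. C.-C. Yao. Dominant-strategy versus Bayesian multi-item auctions: Maximum revenue determination and comparison. In *EC*, 2017.

[27] L. Zhou. On a conjecture by Gale about one-sided matching problems. *Journal of Economic Theory*, 1990.

# A XOS valuations

A valuation $v$ is XOS if it is a maximum of nonnegative additive functions; this class contains the monotone submodular valuations (see [12]). For a bundle $S$, let $a^S$ be one of these additive functions with $a^S(S)=v(S)$. Options, including the interim outcomes $x(v)$ of $M$, are now distributions over bundles.

**Theorem 16.** *For agents with XOS valuations, every BIC mechanism is $O(\log^2n/\log\log n)$-preserved by a DSIC mechanism.*

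*Proof.* Let $\eta=\epsilon/(64n)$, $L=L(\eta)$ and $\alpha=\epsilon/(4L)$. Process the agents in order, defining loads and the set $D$ from the marginals of the chosen options as in Lemma 4. After all options are chosen, each agent independently, with probability $\alpha$, *claims* a bundle drawn from her option. She receives those of its items that no earlier agent claimed.

Fix an agent and the earlier reports, and let $Q$ be the random set of items claimed earlier. Each item outside $D$ lies in $Q$ with probability at most $\alpha L=\epsilon/4$. The agent's options are the distributions $x(v')$ with $D$ removed. We set $U(v,o)=\mathrm E_{S\sim o,\,Q}[v(S\setminus Q)]$, so that her actual utility is $\alpha U(v,o)$.

By monotonicity and BIC, $U(v,o)\le u(v)$ for every option. Her own option has $U$-value at least $(1-\epsilon/4)(u(v)-r_D(v))$, where $r_D(v)=\mathrm E_{S\sim x(v)}[a^S(S\cap D)]$. Call $v$ bad if $r_D(v)>\epsilon u(v)/4$. If the bad types have probability at most $1/(4n)$, apply Lemma 3, designating each other type's own option. Otherwise offer nothing. This mechanism is DSIC.

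Property (a) of Definition 1 holds after every history, so $\Pr[j\in D]\le\eta$ as in Lemma 4. Hence $\mathrm E_D[r_D(v)]\le\eta u(v)$, and each type is bad with probability at most $1/(16n)$. As in Lemma 5, with probability at least $1/2$ a menu is offered and $v$ is not bad. Her interim utility is therefore at least $\alpha(1-\epsilon/2)u(v)/(2e)$. □

# B Agents with private budgets

We return to additive or unit-demand agents, and allow nonnegative, possibly random, payments. A type is now a pair $t=(v,B)$, whose components may be correlated. Utility is expected value minus expected payment, or $-\infty$ if the payment exceeds $B$ with positive probability. Welfare is still the total expected value. The case $B=0$ is the model of Section 2, so the lower bound of Theorem 14 continues to apply.

Let $M$ be BIC with nonnegative interim utilities $u(t)$, and write $V(t)=v\cdot x(t)$. The welfare of $M$ is its total utility plus its revenue. We approximate the two parts separately.

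**Lemma 17.** *Some DSIC mechanism $O(\log d/\log\log d)$-preserves $M$.*

*Proof.* Options now include a payment distribution. Shrinking an option by a positive factor does not change who can afford it. Lemma 3 applies once negative utilities are replaced by zero. Lemma 4 and the first scheme of Lemma 5 are unchanged. It remains to give a scheme for $\eta=\epsilon/(64n^2)$.

For each report $t'$, include a *paid* option, consisting of $x(t')_R$ and the interim payment distribution of $t'$. Also include a *free* option $x(t')_R/n$. Call $t$ bad if $v\cdot x(t)_D>\epsilon V(t)/(4n)$. This has probability at most $1/(16n)$.

For a type that is not bad, designate the best among her own paid option and all the free options, and let $Y$ be its utility. Her own free option shows that $Y\ge V(t)/(2n)$. Hence
$$u(t)\le Y+v\cdot x(t)_D\le(1+\epsilon/2)Y.$$
No paid option is worth more than $u(t)$ to her, so the designated option is nearly optimal as Lemma 3 requires. Also $\mathrm E[y_j]\le q_j+1/n$.

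Apply Lemma 3 when the bad types have probability at most $1/(4n)$, and offer nothing otherwise. This gives (a). With probability at least $1/2$ a menu is offered and $t$ is not bad. She then gets at least $Y/e\ge u(t)/(2e)$, which gives (b). □

For the revenue, we cap values at budgets [8, 11] and use the posted price argument of [13], which was applied to capped values in [16].

**Lemma 18.** *Some DSIC mechanism has welfare at least half the revenue of $M$.*

*Proof.* Scale $x_i(t_i)$ down to a lottery $\hat x_i$ with $v_i\cdot\hat x_i=\min(V_i(t_i),B_i)$, and set $p_j=\frac12\sum_i\mathrm E[v_{ij}\hat x_{ij}]$. No type pays more than $\min(V_i(t_i),B_i)$ in expectation, so the revenue of $M$ is at most $2\sum_jp_j$.

Let each agent in turn buy her favorite affordable lottery from the remaining fractional supply $s$, at price $p_j$ per unit of item $j$. Agent $i$ can afford the lottery with coordinates $s_j\hat x_{ij}\mathbf 1[v_{ij}\ge p_j]$. The supply she faces is independent of her type, and $\mathrm E[s_j]\ge\sigma_j$, where $\sigma_j$ is the expected amount left at the end. Since $\sum_i\mathrm E[\hat x_{ij}]\le1$, total utility is at least
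$$\sum_j\sigma_j\sum_i\mathrm E[\hat x_{ij}(v_{ij}-p_j)^+]\ge\sum_j\sigma_jp_j.$$
The revenue is $\sum_j(1-\sigma_j)p_j$, so the welfare is at least $\sum_jp_j$. □

Both mechanisms always offer the empty option, and welfare is at least total utility. Taking the better of the two gives the following.

**Theorem 19.** *For additive or unit-demand agents with private budgets, some budget-respecting DSIC mechanism obtains an $\Omega(\log\log d/\log d)$ fraction of the welfare of any BIC, interim individually rational mechanism. It gives every truthful agent nonnegative expected utility, whatever the others report.*
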